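\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Michael-Simon inequalities in high codimension]{Michael-Simon inequalities with constants independent of the codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a Michael-Simon inequality in manifolds with nonnegative sectional curvature whose constant does not depend on the codimension. It is optimal up to a factor that depends only on the asymptotic volume ratio $\theta$ and is of order $\sqrt{\log(2/\theta)}$. In Euclidean space, we show that $n$-dimensional minimal submanifolds of any codimension satisfy the sharp isoperimetric inequality up to a factor $e^{-3/\sqrt{n}}$. For minimal surfaces of any codimension, we obtain $|\partial \Sigma|^2 \geq \frac{10\pi}{3} \, |\Sigma|$.
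\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $n \geq 2$, $m \geq 1$, and $N=n+m$. We write $B^k$ for the unit ball in $\R^k$. If $M$ is a complete noncompact $N$-manifold with nonnegative Ricci curvature, then the volume of a geodesic ball of radius $r$, divided by $|B^N| \, r^N$, decreases to a limit $\theta \in [0,1]$ as $r \to \infty$. This limit is the asymptotic volume ratio of $M$.

Let $\Sigma \subset M$ be a compact $n$-dimensional submanifold, possibly with boundary, and let $H$ be its mean curvature vector (the trace of the second fundamental form). Brendle \cite{Brendle2} showed that, if $M$ has nonnegative sectional curvature and $m \geq 2$, then
\begin{equation}
\label{brendle}
\int_\Sigma \sqrt{|\nabla^\Sigma f|^2 + f^2 |H|^2} + \int_{\partial \Sigma} f \geq C(n,m) \, \theta^{\frac{1}{n}} \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}
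\end{equation}
for every positive smooth function $f$, where
\[C(n,m) = n \, \Big ( \frac{(n+m) \, |B^{n+m}|}{m \, |B^m|} \Big )^{\frac{1}{n}}.\]
For $m=2$ this is the sharp constant $n \, |B^n|^{\frac{1}{n}}$. However, $C(n,m) \sim n \sqrt{2\pi/m}$ as $m \to \infty$, so \eqref{brendle} degenerates in high codimension.

Our first result removes the dependence on $m$. We write $\Ric_k \geq 0$ if $\sum_{i=1}^k \sec(v,e_i) \geq 0$ whenever $v,e_1,\hdots,e_k$ are orthonormal. Nonnegative sectional curvature implies this condition for every $k$.

\begin{theorem}
\label{thm.riemannian}
Suppose that $M$ is a complete noncompact $(n+m)$-manifold with $\Ric_{n-1} \geq 0$ and asymptotic volume ratio $\theta>0$. For every compact $n$-dimensional submanifold $\Sigma$, with or without boundary, and every positive smooth function $f$ on $\Sigma$, we have
\[\int_\Sigma \sqrt{|\nabla^\Sigma f|^2 + f^2 |H|^2} + \int_{\partial \Sigma} f \geq \frac{n \, |B^n|^{\frac{1}{n}} \, \theta^{\frac{1}{n}}}{20 \sqrt{\log(2/\theta)}} \, \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}.\]
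\end{theorem}

The choice $f=1$ gives an isoperimetric inequality.

\begin{corollary}
\label{cor.riemannian}
If $M$ and $\Sigma$ are as in Theorem \ref{thm.riemannian} and $\Sigma$ is minimal, then
\[|\partial \Sigma| \geq \frac{n \, |B^n|^{\frac{1}{n}} \, \theta^{\frac{1}{n}}}{20 \sqrt{\log(2/\theta)}} \, |\Sigma|^{\frac{n-1}{n}}.\]
\end{corollary}

No constant larger than $n \, |B^n|^{\frac{1}{n}} \, \theta^{\frac{1}{n}}$ is possible. To see this, let $M_0$ be a smoothed $n$-dimensional round cone, and consider large balls in $M_0 \times \{0\} \subset M_0 \times \R^m$. Thus Theorem \ref{thm.riemannian} is optimal up to the factor $20 \sqrt{\log(2/\theta)}$, uniformly in $n$ and $m$. It improves on \eqref{brendle} once $m$ exceeds a universal multiple of $n \log(2/\theta)$.

The curvature assumption in \eqref{brendle} has been weakened by Wang \cite{Wang}, by Ma and Wu \cite{Ma-Wu}, and by Kwong, Lee, and Ricci \cite{Kwong-Lee-Ricci}. The hypothesis $\Ric_{n-1} \geq 0$ is the one used in \cite{Kwong-Lee-Ricci}. To our knowledge, all earlier constants in this setting tend to zero as $m \to \infty$. For hypersurfaces, Deng \cite{Deng} has proved an $L^2$ inequality assuming only nonnegative Ricci curvature.

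In Euclidean space we can say much more. There the sharp constant is known for $m \leq 2$ by work of Brendle \cite{Brendle1}, and for $m \leq 4$ by recent work of Han and Xu \cite{Han-Xu}. The original constant of Michael and Simon \cite{Michael-Simon} is independent of $m$, but it is exponentially small in $n$. The next theorem shows that the sharp constant is asymptotically correct in every codimension.

\begin{theorem}
\label{thm.asymptotic}
For every compact $n$-dimensional submanifold $\Sigma \subset \R^{n+m}$ and every positive smooth function $f$ on $\Sigma$, we have
\[\int_\Sigma \big ( |\nabla^\Sigma f| + f \, |H| \big ) + \int_{\partial \Sigma} f \geq e^{-\frac{3}{\sqrt{n}}} \, n \, |B^n|^{\frac{1}{n}} \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}.\]
\end{theorem}

For small $n$, the following two estimates are stronger.

\begin{theorem}
\label{thm.half}
For $\Sigma$ and $f$ as in Theorem \ref{thm.asymptotic}, we have
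\[\int_\Sigma \sqrt{|\nabla^\Sigma f|^2 + f^2 |H|^2} + \int_{\partial \Sigma} f \geq \frac{1}{2} \, n \, |B^n|^{\frac{1}{n}} \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}.\]
\end{theorem}

\begin{theorem}
\label{thm.surfaces}
For $\Sigma$ and $f$ as in Theorem \ref{thm.asymptotic}, with $n=2$ and $m \geq 4$, we have
\[\Big ( \int_\Sigma \sqrt{|\nabla^\Sigma f|^2 + f^2 |H|^2} + \int_{\partial \Sigma} f \Big )^2 \geq \frac{10\pi}{3} \, \frac{m+2}{m+1} \int_\Sigma f^2.\]
\end{theorem}

\begin{corollary}
\label{cor.euclidean}
A compact $n$-dimensional minimal submanifold of Euclidean space, of any codimension, satisfies
\[|\partial \Sigma| \geq \max \Big \{ \frac{1}{2}, \, e^{-\frac{3}{\sqrt{n}}} \Big \} \, n \, |B^n|^{\frac{1}{n}} \, |\Sigma|^{\frac{n-1}{n}}.\]
If $n=2$, then $|\partial \Sigma|^2 \geq \frac{10\pi}{3} \, |\Sigma|$.
\end{corollary}

For $m=4$, Theorem \ref{thm.surfaces} recovers the sharp constant $4\pi$ of \cite{Han-Xu}. The best earlier bound that we know for minimal surfaces of arbitrary codimension is Stone's inequality $|\partial \Sigma|^2 \geq 2\sqrt{2} \, \pi \, |\Sigma|$ (cf. \cite{Stone}).

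For $L^p$ Sobolev inequalities with $p \geq 2$, more is known in arbitrary codimension. Balogh, Krist\'aly, and Mester \cite{Balogh-Kristaly-Mester} found asymptotically sharp constants on minimal submanifolds, and Xu and Zhu \cite{Xu-Zhu} found the sharp ones. Case and Mengesha \cite{Case-Mengesha} proved the sharp $L^2$ inequality on general submanifolds. These results do not cover the isoperimetric case $p=1$, which is the subject of this paper.

One expects \eqref{brendle} to hold with $n \, |B^n|^{\frac{1}{n}}$ in place of $C(n,m)$ for every $m$. We do not prove this. Nor do we know how to remove the logarithm from Theorem \ref{thm.riemannian}.

Theorems \ref{thm.riemannian} and \ref{thm.half} are proved in Section \ref{sec.riemannian}. We map $M$ to $\R^n$ by $n$ randomly chosen distance functions and use optimal transport in $\R^n$. The idea of transporting a linear projection of $\Sigma$ is due to Castillon \cite{Castillon}, and averages over projections are also used in \cite{Firester-Tsiamis}. The dependence on $m$ disappears because the gradient of a random distance function has a small component in each fixed direction.

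Theorem \ref{thm.asymptotic} is proved in Section \ref{sec.asymptotic}. We smooth the volume measure of $\Sigma$ by the ambient heat flow and transport the result to a Gaussian. Caffarelli's contraction theorem then allows us to truncate the transport map at small cost. The heat flow has been used to prove Michael-Simon inequalities in \cite{DGPR}, and our Jacobian computation is modeled on \cite{Cordero}. In Section \ref{sec.surfaces}, we prove Theorem \ref{thm.surfaces} by projecting to $\R^6$.

\section{Proof of Theorems \ref{thm.riemannian} and \ref{thm.half}}
\label{sec.riemannian}

Let $M$, $\Sigma$, and $f$ be as in Theorem \ref{thm.riemannian}. We denote the ambient gradient and Hessian by $\nabla$ and $D^2$, and the outward co-normal of $\partial \Sigma$ by $\eta$. For a vector field $X$ along $\Sigma$, let $\Div_\Sigma X$ be the trace of its covariant derivative over $T\Sigma$. If $X$ is Lipschitz, the divergence theorem gives
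\begin{equation}
\label{first.variation}
\int_\Sigma f \, \Div_\Sigma X = -\int_\Sigma \langle X,\nabla^\Sigma f + fH \rangle + \int_{\partial \Sigma} f \, \langle X,\eta \rangle.
\end{equation}
We write the right hand side as $\int \langle X,\nu \rangle \, d\mu$. Here $\nu$ is a measurable unit vector field, and $\mu$ is a measure on $\Sigma$ with total mass
\[\mu(\Sigma) = \int_\Sigma \sqrt{|\nabla^\Sigma f|^2 + f^2 |H|^2} + \int_{\partial \Sigma} f.\]
In this section, we normalize $f$ so that $w := f^{\frac{n}{n-1}}$ has integral $1$.

We call a function on $M$ \textit{admissible} if it is locally semiconvex, and is smooth on an open set containing almost every point of $\Sigma$ and almost every point of $\partial \Sigma$.

\begin{lemma}
\label{lem.semiconvex}
If $\psi$ is admissible, then $\int_\Sigma f \, \Div_\Sigma \nabla \psi \leq \int \langle \nabla \psi,\nu \rangle \, d\mu$, where the integrand on the left is computed pointwise almost everywhere.
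\end{lemma}

\textbf{Proof.}
The restriction of $\psi$ to $\Sigma$ is Lipschitz and semiconvex. Hence its distributional Laplacian in the interior of $\Sigma$ is a measure with nonnegative singular part. The absolutely continuous part has density $\Div_\Sigma \nabla \psi + \langle H,\nabla \psi \rangle$, which is bounded from below. Let $\chi_\tau = \min \{1,\tau^{-1} \operatorname{dist}_\Sigma(\cdot,\partial \Sigma)\}$. Testing with $\chi_\tau f$ gives
\[\int_\Sigma \chi_\tau f \, \Div_\Sigma \nabla \psi \leq -\int_\Sigma \chi_\tau \, \langle \nabla \psi,\nabla^\Sigma f + fH \rangle - \int_\Sigma f \, \langle \nabla \psi,\nabla^\Sigma \chi_\tau \rangle.\]
The field $\nabla \psi$ is bounded on $\Sigma$, and is continuous near almost every point of $\partial \Sigma$. By dominated convergence, the last term (with its sign) tends to $\int_{\partial \Sigma} f \, \langle \nabla \psi,\eta \rangle$ as $\tau \to 0$. The lemma follows. \\

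\begin{proposition}
\label{prop.transport}
Let $\ell_1,\hdots,\ell_n$ be admissible functions with $\Div_\Sigma \nabla \ell_j \geq -\varepsilon$ almost everywhere on $\Sigma$, where $\varepsilon \geq 0$. Let $J$ be the absolute Jacobian of the map $\ell = (\ell_1,\hdots,\ell_n): \Sigma \to \R^n$. Put
\[K = \{z \in \R^n: |z| \leq 1, \, z_1,\hdots,z_n \geq 0\}.\]
Then
\[n \, |K|^{\frac{1}{n}} \int_\Sigma w \, J^{\frac{1}{n}} \leq \int \Big ( \sum_{j=1}^n \langle \nabla \ell_j,\nu \rangle^2 \Big )^{\frac{1}{2}} d\mu + n\varepsilon \int_\Sigma f.\]
If $M=\R^N$ and the $\ell_j$ are linear, the same holds with $\varepsilon=0$ and with $K$ replaced by the closed unit ball.
\end{proposition}

\textbf{Proof.}
Let $A$ be the set of interior points of $\Sigma$ near which $\ell$ is smooth and $J>0$. We may assume that $a := \int_A w$ is positive. Note that $a \leq 1$. By the area formula, $\ell$ pushes the probability measure $a^{-1} w \, 1_A \, d\text{\rm vol}$ forward to a measure with density
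\[\rho(b) = \frac{1}{a} \sum_{x \in A, \, \ell(x)=b} \frac{w(x)}{J(x)}.\]
By the theorems of Brenier \cite{Brenier} and McCann \cite{McCann}, there is a convex function $\Psi: \R^n \to \R$ whose gradient takes values in $K$ and pushes $\rho$ forward to the uniform measure on $K$. Its Alexandrov Hessian satisfies $\det D^2 \Psi = |K| \, \rho$ almost everywhere on $\{\rho>0\}$. Since $\ell$ is a local diffeomorphism on $A$, it follows that
\begin{equation}
\label{monge.ampere}
\det D^2 \Psi(\ell(x)) \geq \frac{|K| \, w(x)}{J(x)}
\end{equation}
for almost every $x \in A$.

Let $\Psi_\delta$ be a standard mollification of $\Psi$. Then $\Psi_\delta$ is smooth and convex, $\nabla \Psi_\delta \in K$ everywhere, and $D^2 \Psi_\delta \to D^2 \Psi$ almost everywhere as $\delta \to 0$. Put $\psi = \Psi_\delta \circ \ell$. This function is admissible, since either $\Psi_\delta$ is nondecreasing in each variable or $\ell$ is linear. The matrix $\langle \nabla^\Sigma \ell_i,\nabla^\Sigma \ell_j \rangle$ is positive semidefinite with determinant $J^2$. Hence, almost everywhere on $\Sigma$,
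\begin{align*}
\Div_\Sigma \nabla \psi &= \sum_{i,j} \partial_i \partial_j \Psi_\delta(\ell) \, \langle \nabla^\Sigma \ell_i,\nabla^\Sigma \ell_j \rangle + \sum_j \partial_j \Psi_\delta(\ell) \, \Div_\Sigma \nabla \ell_j \\
&\geq n \, \big ( J^2 \det D^2 \Psi_\delta(\ell) \big )^{\frac{1}{n}} - n\varepsilon.
\end{align*}
Since $|\nabla \Psi_\delta| \leq 1$, we also have $\langle \nabla \psi,\nu \rangle \leq (\sum_j \langle \nabla \ell_j,\nu \rangle^2)^{\frac{1}{2}}$. We now apply Lemma \ref{lem.semiconvex} and let $\delta \to 0$. The proposition follows from Fatou's lemma, \eqref{monge.ampere}, and the identity $f \, w^{\frac{1}{n}} = w$. \\

We will apply Proposition \ref{prop.transport} to squared distance functions. By averaging, $\Ric_{n-1} \geq 0$ implies $\Ric_k \geq 0$ for $n-1 \leq k \leq N-1$. In particular, the Ricci curvature is nonnegative.

\begin{lemma}
\label{lem.hessian}
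Let $F = \frac{1}{2} \, d(\cdot,p)^2$, and suppose that $x$ is not in the cut locus of $p$. Then the trace of $D^2 F(x)$ over any $n$-plane is at most $n$.
\end{lemma}

\textbf{Proof.}
We may assume that $x \neq p$. Let $e_0$ be the gradient of $d(\cdot,p)$ at $x$, so that $D^2 F(e_0,\cdot) = \langle e_0,\cdot \rangle$. The given plane is spanned by $e_1,\hdots,e_{n-1}$ and $\cos \alpha \, e_0 + \sin \alpha \, e_n$, for some angle $\alpha$ and some orthonormal system $e_0,\hdots,e_n$. Put $T_k = \sum_{i=1}^k D^2 F(e_i,e_i)$. We apply the second variation formula to the parallel extensions of the $e_i$, multiplied by a linear function that vanishes at $p$. Since $\Ric_k \geq 0$, this gives $T_k \leq k$ for $k=n-1$ and $k=n$. The trace in question equals $\cos^2 \alpha \, (T_{n-1}+1) + \sin^2 \alpha \, T_n$, which is at most $n$. \\

Fix a point $o \in M$, and let $r_0 = \max_{x \in \Sigma} d(o,x)$. For $r>0$ and $p \in M$, define
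\[\ell_p = -\frac{\sqrt{N+2}}{2(r+r_0)} \, d(\cdot,p)^2, \qquad \theta_r = \theta \, \Big ( \frac{r}{r+r_0} \Big )^N.\]

\begin{lemma}
\label{lem.distribution}
Let $p$ be uniformly distributed in the geodesic ball of radius $r$ around $o$. Fix $x \in \Sigma$, and let $v = \nabla \ell_p(x)$.
\begin{itemize}
\item[(i)] For each unit vector $e \in T_x M$, we have $\E \langle v,e \rangle^2 \leq 4 \log(2/\theta_r)$.
\item[(ii)] The orthogonal projection of $v$ to $T_x \Sigma$ has a density bounded by $(2\pi)^{-\frac{n}{2}} \, \theta_r^{-1}$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Almost surely, $v = \sqrt{N+2} \, \xi$, where $\xi = (r+r_0)^{-1} \exp_x^{-1}(p)$ lies in the unit ball of $T_x M$. Inside the cut locus, the Jacobian of $\exp_x$ is at most $1$. Moreover, the ball in which $p$ is chosen has volume at least $\theta \, |B^N| \, r^N$. Therefore, the law of $\xi$ is at most $\theta_r^{-1}$ times the law of a uniformly distributed point $\zeta \in B^N$.

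The moments of $\langle \zeta,e \rangle$ are given by
\[\E \langle \zeta,e \rangle^{2k} = \frac{1 \cdot 3 \cdots (2k-1)}{(N+2)(N+4) \cdots (N+2k)}.\]
So the even moments of $\sqrt{N+2} \, \langle \zeta,e \rangle$ are bounded by those of a standard Gaussian. This implies $\E \exp(\frac{1}{4} \langle v,e \rangle^2) \leq \sqrt{2} \, \theta_r^{-1}$, and (i) follows from Jensen's inequality.

The density in (ii) is at most $\theta_r^{-1} \, (N+2)^{-\frac{n}{2}} \, |B^m|/|B^N|$. Since $(\log \Gamma)'(s) \leq \log s$, we have
\[\frac{|B^m|}{|B^N|} = \pi^{-\frac{n}{2}} \, \frac{\Gamma(\frac{N}{2}+1)}{\Gamma(\frac{m}{2}+1)} \leq \Big ( \frac{N+2}{2\pi} \Big )^{\frac{n}{2}}.\]
This proves (ii). \\

We next estimate random determinants.

\begin{lemma}
\label{lem.gaussian.det}
If $G_1,\hdots,G_n$ are independent standard Gaussian vectors in $\R^n$, then $\E \log |\det(G_1,\hdots,G_n)| \geq n \log \frac{\sqrt{n}}{2}$.
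\end{lemma}

\textbf{Proof.}
The square of the determinant is distributed as a product of independent variables $\chi_1^2,\hdots,\chi_n^2$, and $\E \log \chi_k^2 = \log 2 + (\log \Gamma)'(\frac{k}{2})$. For $k=1$, this equals $-1.27\ldots > -\log 4$. For $k \geq 2$, it exceeds $\log(k-1)$, because $(\log \Gamma)'(s) > \log(s-\frac{1}{2})$. It remains to check that $(n-1)! \geq 4 \, (\frac{n}{4})^n$. This is true for $n=2$ and $n=3$. It follows by induction for larger $n$, since $\frac{e}{4} \, (n+1) \leq n$ for $n \geq 3$. \\

\begin{lemma}
\label{lem.det}
Let $v_1,\hdots,v_n$ be independent random vectors in $\R^n$ with densities bounded by $(|B^n| \, R^n)^{-1}$. Then $\E \, |\det(v_1,\hdots,v_n)|^{\frac{1}{n}} \geq R/\sqrt{8}$.
\end{lemma}

\textbf{Proof.}
By scaling, we may take $R=1$. Let $Z_1,\hdots,Z_n$ be independent and uniformly distributed in $B^n$. The rearrangement inequality of Paouris and Pivovarov \cite{Paouris-Pivovarov} states, in this case, that
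\[\mathbb{P} \big ( |\det(v_1,\hdots,v_n)| \leq s \big ) \leq \mathbb{P} \big ( |\det(Z_1,\hdots,Z_n)| \leq s \big )\]
for all $s \geq 0$. So it suffices to treat the $Z_j$. We may write $Z_j = G_j/|\hat{G}_j|$, where $\hat{G}_j$ is a standard Gaussian vector in $\R^{n+2}$ and $G_j$ consists of its first $n$ coordinates. Since $\E \log |\hat{G}_j| \leq \frac{1}{2} \log(n+2)$, Lemma \ref{lem.gaussian.det} and Jensen's inequality give
\[\E \, |\det(Z_1,\hdots,Z_n)|^{\frac{1}{n}} \geq \frac{1}{2} \, \sqrt{\frac{n}{n+2}} \geq \frac{1}{\sqrt{8}}.\]
This proves the lemma. \\

We can now prove Theorem \ref{thm.riemannian}. Choose $p_1,\hdots,p_n$ independently and uniformly in the ball of radius $r$ around $o$, and let $\ell_j = \ell_{p_j}$. These functions are locally semiconvex. The cut locus relation is symmetric, and each cut locus is closed and has measure zero. By Fubini's theorem, the $\ell_j$ are therefore almost surely admissible. By Lemma \ref{lem.hessian}, Proposition \ref{prop.transport} applies with $\varepsilon = n\sqrt{N+2}/(r+r_0)$.

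At each point $x \in \Sigma$, Lemmas \ref{lem.distribution} and \ref{lem.det} give
\[\E \, J^{\frac{1}{n}} \geq \frac{\sqrt{2\pi}}{\sqrt{8}} \, \Big ( \frac{\theta_r}{|B^n|} \Big )^{\frac{1}{n}}, \qquad \E \Big ( \sum_{j=1}^n \langle \nabla \ell_j,\nu \rangle^2 \Big )^{\frac{1}{2}} \leq 2 \sqrt{n \log(2/\theta_r)}.\]
We take the expectation in Proposition \ref{prop.transport}, use $|K| = 2^{-n} \, |B^n|$, and let $r \to \infty$. The result is
\[\mu(\Sigma) \geq \frac{\sqrt{\pi n}}{8} \, \frac{\theta^{\frac{1}{n}}}{\sqrt{\log(2/\theta)}}.\]
The bound $\Gamma(\frac{n}{2}+1) \geq (\frac{n}{2e})^{\frac{n}{2}}$ implies
\begin{equation}
\label{stirling}
n \, |B^n|^{\frac{1}{n}} \leq \sqrt{2\pi e n}.
\end{equation}
Since $8\sqrt{2e} < 20$, Theorem \ref{thm.riemannian} follows.

To prove Theorem \ref{thm.half}, we take $\ell_j(x) = \langle G_j,x \rangle$, where $G_1,\hdots,G_n$ are independent standard Gaussian vectors in $\R^N$. Then $\E \, J^{\frac{1}{n}} \geq \frac{\sqrt{n}}{2}$ by Lemma \ref{lem.gaussian.det}, and $\E \, (\sum_j \langle G_j,\nu \rangle^2)^{\frac{1}{2}} \leq \sqrt{n}$. The last statement of Proposition \ref{prop.transport} now gives $\mu(\Sigma) \geq \frac{1}{2} \, n \, |B^n|^{\frac{1}{n}}$, as required.

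\section{Proof of Theorem \ref{thm.asymptotic}}
\label{sec.asymptotic}

Let $\Sigma \subset \R^N$, and let $\Omega \subset \Sigma$ be a nonempty compact domain with Lipschitz boundary. Put
\[h = \frac{1}{|\Omega|} \, \Big ( |\partial \Omega| + \int_\Omega |H| \Big ).\]
By the divergence theorem, every Lipschitz vector field $Y$ along $\Omega$ satisfies
\begin{equation}
\label{divergence.bound}
\frac{1}{|\Omega|} \int_\Omega \Div_\Sigma Y \leq h \, \sup_\Omega |Y|.
\end{equation}
Applying this to the position vector shows that $h>0$. Our goal is a lower bound for $h \, |\Omega|^{\frac{1}{n}}$.

Let $\gamma_t$ be the centered Gaussian density on $\R^N$ with covariance $tI$, and let $G$ be a standard Gaussian vector in $\R^N$. For $x \in \R^N$ and $t>0$, we define
\[\rho_t(x) = \frac{1}{|\Omega|} \int_\Omega \gamma_t(x-y) \, d\text{\rm vol}(y), \qquad v_t = -\log \rho_t,\]
and
\begin{equation}
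\label{def.S}
S(x,t) = \E \log \frac{\gamma_t(\sqrt{t} \, G)}{\rho_t(x+\sqrt{t} \, G)} = \E \, v_t(x+\sqrt{t} \, G) - \frac{N}{2} \log(2\pi e t).
\end{equation}
The matrix $t^{-1} I - D^2 v_t$ is $t^{-2}$ times the covariance matrix of a probability measure on $\Omega$. Hence $D^2 v_t$ is bounded, and
\begin{equation}
\label{semiconcave}
D^2 v_t \leq t^{-1} I.
\end{equation}
The function $v_t$ and its derivatives grow at most polynomially, so $S$ is smooth and we may differentiate under the expectation. Below, $|\cdot|$ denotes the Hilbert-Schmidt norm when applied to a matrix, and $P$ denotes the orthogonal projection to $T_x \Sigma$.

\begin{lemma}
\label{lem.bessel}
If $T: \R^N \to \R^N$ is Lipschitz and $X(x) = \E \, T(x+\sqrt{t} \, G)$, then
\[\E \, |T(x+\sqrt{t} \, G)|^2 \geq |X(x)|^2 + t \, |DX(x)|^2.\]
\end{lemma}

\textbf{Proof.}
Gaussian integration by parts gives $\E \, [G_j \, T(x+\sqrt{t} \, G)] = \sqrt{t} \, \partial_j X(x)$, where $G_1,\hdots,G_N$ are the coordinates of $G$. The claim is Bessel's inequality for the orthonormal system $1,G_1,\hdots,G_N$. \\

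\begin{lemma}
\label{lem.evolution}
The function $S$ satisfies
\[-\partial_t S \geq \frac{1}{2} \, |\nabla S|^2 + \frac{1}{2t} \, |I - t \, D^2 S|^2.\]
\end{lemma}

\textbf{Proof.}
We have $\partial_t v_t = \frac{1}{2} \, (\Delta v_t - |\nabla v_t|^2)$. Differentiating \eqref{def.S}, we find
\[\partial_t S = \Delta S - \frac{1}{2} \, \E \, |\nabla v_t(x+\sqrt{t} \, G)|^2 - \frac{N}{2t}.\]
By Lemma \ref{lem.bessel}, the expectation is at least $|\nabla S|^2 + t \, |D^2 S|^2$. Completing the square gives the result. \\

\begin{proposition}
\label{prop.entropy}
For every $t>0$,
\[\frac{1}{|\Omega|} \int_\Omega S(\cdot,t) \leq \log |\Omega| - \frac{n}{2} \log(2\pi e t) + h \sqrt{nt}.\]
\end{proposition}

\textbf{Proof.}
Fix $t$, and let $\kappa = \sqrt{t/n}$. Define a $C^1$ map $\Theta: \R^N \to \R^N$ by
\[\Theta(\xi) = \begin{cases} (1-\frac{\kappa}{2} \, |\xi|) \, \xi & \text{if $\kappa \, |\xi| \leq 1$,} \\ \frac{1}{2\kappa} \, \frac{\xi}{|\xi|} & \text{if $\kappa \, |\xi| \geq 1$.} \end{cases}\]
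Then $|\Theta| \leq \frac{1}{2\kappa}$, the matrix $D\Theta$ is symmetric, and $0 \leq I-D\Theta(\xi) \leq \kappa \, |\xi| \, I$. Put $Y = \Theta(\nabla S)$, $A = D\Theta(\nabla S)$, and $Q = I - t \, D^2 S$. At each point of $\Omega$,
\begin{align*}
2t \, \Div_\Sigma Y &= 2 \tr(PA) - 2 \tr(PAQ) \\
&\geq 2 \tr(PA) - |PA|^2 - |Q|^2 \\
&= n - |P(I-A)|^2 - |Q|^2 \\
&\geq n - t \, |\nabla S|^2 - |Q|^2.
\end{align*}
By Lemma \ref{lem.evolution}, $\Div_\Sigma Y \geq \frac{n}{2t} + \partial_t S$. Hence \eqref{divergence.bound} gives
\begin{equation}
\label{entropy.derivative}
\frac{d}{dt} \Big ( \frac{1}{|\Omega|} \int_\Omega S + \frac{n}{2} \log t \Big ) \leq \frac{h}{2} \, \sqrt{\frac{n}{t}}.
\end{equation}

It remains to examine the limit $t \to 0$. We have $S(x,t) + \frac{n}{2} \log t = \log |\Omega| - \E \log Z_t$, where
\[Z_t = t^{-\frac{n}{2}} \int_\Omega \exp \Big ( \frac{\langle G,y-x \rangle}{\sqrt{t}} - \frac{|y-x|^2}{2t} \Big ) \, d\text{\rm vol}(y).\]
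If $x$ is an interior point of $\Omega$, rescaling around $x$ gives
\[\liminf_{t \to 0} Z_t \geq (2\pi)^{\frac{n}{2}} \, e^{\frac{1}{2} |PG|^2}.\]
Restricting the integral to $|y-x| \leq \sqrt{t}$ shows that $Z_t \geq c \, e^{-|G|}$ for all $x \in \Omega$ and $t \leq 1$, where $c>0$ depends only on $\Omega$. Since $\E \, |PG|^2 = n$, Fatou's lemma yields
\[\limsup_{t \to 0} \Big ( \frac{1}{|\Omega|} \int_\Omega S + \frac{n}{2} \log t \Big ) \leq \log |\Omega| - \frac{n}{2} \log(2\pi e).\]
Integrating \eqref{entropy.derivative} finishes the proof. \\

We now use Caffarelli's contraction theorem \cite{Caffarelli}, in the form given in \cite{Chewi-Pooladian}. It states the following. If $e^{-V}$ and $e^{-W}$ are smooth probability densities on $\R^N$, and $D^2 V \leq \beta I \leq D^2 W$ for some $\beta>0$, then the Brenier map from $e^{-V}$ to $e^{-W}$ is $1$-Lipschitz.

\begin{proposition}
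\label{prop.field}
For each $t>0$, there is a smooth map $X: \R^N \to \R^N$ such that $DX$ is symmetric, $0 < DX \leq I$, and
\[\Div_\Sigma X \geq n \, \exp \Big ( \frac{|X|^2}{2nt} - \frac{1}{2} - \frac{S(\cdot,t)}{n} \Big )\]
at each point of $\Sigma$.
\end{proposition}

\textbf{Proof.}
Let $T$ be the Brenier map from $\rho_t$ to $\gamma_t$. By \eqref{semiconcave} and the contraction theorem, $T$ is $1$-Lipschitz. Thus, almost everywhere, $DT$ is symmetric, $0 \leq DT \leq I$, and $\rho_t = \gamma_t(T) \det DT$. Inserting the last identity into \eqref{def.S} gives
\[S(x,t) = \frac{1}{2t} \, \E \, |T(x+\sqrt{t} \, G)|^2 - \frac{N}{2} - \E \log \det DT(x+\sqrt{t} \, G).\]
In particular, the last expectation is finite.

Define $X(x) = \E \, T(x+\sqrt{t} \, G)$. By the concavity of $\log \det$, we have $\log \det DX \geq \E \log \det DT > -\infty$. So the eigenvalues of $DX$ satisfy $0 < \lambda_1 \leq \hdots \leq \lambda_N \leq 1$. Using Lemma \ref{lem.bessel}, we obtain
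\[S \geq \frac{|X|^2}{2t} + \sum_{i=1}^N \Big ( \frac{\lambda_i^2-1}{2} - \log \lambda_i \Big ).\]
Every term in the sum is nonnegative. We discard those with $i>n$, which is the step that eliminates the codimension. This leaves
\[S \geq \frac{|X|^2}{2t} - \frac{n}{2} - \log(\lambda_1 \cdots \lambda_n).\]
Since $\Div_\Sigma X = \tr(P \, DX) \geq \lambda_1 + \hdots + \lambda_n \geq n \, (\lambda_1 \cdots \lambda_n)^{\frac{1}{n}}$, the proposition follows. \\

\begin{corollary}
\label{cor.truncation}
For each $t>0$, there is a Lipschitz vector field $Y$ along $\Sigma$ such that $|Y| \leq 1$ and, almost everywhere on $\Sigma$,
\[\Div_\Sigma Y \geq \sqrt{\frac{n}{t}} \, \exp \Big ( -\frac{S(\cdot,t)}{n} \Big ) - \sqrt{\frac{e}{nt}}.\]
\end{corollary}

\textbf{Proof.}
Let $X$ be as in Proposition \ref{prop.field}. Put $R = \sqrt{nt/e}$ and $Y = X/\max \{|X|,R\}$. Almost everywhere on $\Sigma \cap \{|X| \leq R\}$, we have $\Div_\Sigma Y = R^{-1} \Div_\Sigma X$. On $\Sigma \cap \{|X|>R\}$, we write $\omega = X/|X|$ and use $0 < DX \leq I$ to obtain
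\[\Div_\Sigma Y = \frac{\Div_\Sigma X - \langle \omega,DX \, P\omega \rangle}{|X|} \geq \frac{\Div_\Sigma X}{|X|} - \frac{1}{R}.\]
In both cases,
\[\Div_\Sigma Y \geq \frac{\Div_\Sigma X}{\max \{|X|,R\}} - \frac{1}{R}.\]
Let $s = |X|/\sqrt{nt}$. Then
\[\max \{|X|,R\} = \sqrt{nt} \, \max \{s,e^{-\frac{1}{2}}\} \leq \sqrt{nt} \, e^{\frac{s^2-1}{2}}.\]
The claim now follows from Proposition \ref{prop.field}. \\

We can now prove Theorem \ref{thm.asymptotic}. We combine \eqref{divergence.bound}, Corollary \ref{cor.truncation}, Jensen's inequality, and Proposition \ref{prop.entropy}. This gives
\[h + \sqrt{\frac{e}{nt}} \geq \sqrt{2\pi e n} \, |\Omega|^{-\frac{1}{n}} \, \exp \Big ( -h \, \sqrt{\frac{t}{n}} \Big )\]
for all $t>0$. We choose $t=h^{-2}$, so that the left hand side is at most $h \exp(\sqrt{e/n})$. Since $1+\sqrt{e} < 3$, it follows from \eqref{stirling} that
\begin{equation}
\label{isoperimetric}
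|\partial \Omega| + \int_\Omega |H| \geq e^{-\frac{3}{\sqrt{n}}} \, n \, |B^n|^{\frac{1}{n}} \, |\Omega|^{\frac{n-1}{n}}.
\end{equation}

By Sard's theorem, applied to $f$ and to $f|_{\partial \Sigma}$, the set $\Omega_s = \{f \geq s\}$ is empty or a Lipschitz domain for almost every $s>0$. We apply \eqref{isoperimetric} to $\Omega_s$ and integrate in $s$. By the coarea formula, the left hand side integrates to $\int_\Sigma (|\nabla^\Sigma f| + f \, |H|) + \int_{\partial \Sigma} f$. By Minkowski's inequality,
\[\int_0^\infty |\Omega_s|^{\frac{n-1}{n}} \, ds \geq \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}.\]
Theorem \ref{thm.asymptotic} is proved.

\section{Proof of Theorem \ref{thm.surfaces}}
\label{sec.surfaces}

In this section, $\Sigma$ is a compact surface in $\R^N$ with $N \geq 6$, and $\mu$ and $\nu$ are as in Section \ref{sec.riemannian}. We need a version of the codimension four inequality of Han and Xu \cite{Han-Xu} that applies to linear images of $\Sigma$, and we include a proof. It follows the Alexandrov-Bakelman-Pucci argument of \cite{Brendle1}. The passage from codimension two to codimension four by an estimate on the normal fibers is due to \cite{Han-Xu}.

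\begin{lemma}
\label{lem.convex}
If $C \subset \R^4$ is convex, then $V(\sigma) := |\{y \in \R^4 \setminus C: |y|^2 < \sigma\}|$ is a convex function of $\sigma \in \R$.
\end{lemma}

\textbf{Proof.}
We may assume that $C$ is closed and nonempty. Let $c$ be the point of $C$ nearest to the origin. For $\sigma \leq |c|^2$, we have $V(\sigma) = |B^4| \, \sigma_+^2$. Moreover, $C$ lies in the set $\{\langle y,c \rangle \geq |c|^2\}$. Hence $|B^4| \, \sigma^2 - V(\sigma) = o(\sigma-|c|^2)$ as $\sigma \searrow |c|^2$, and $V$ is differentiable at $|c|^2$. So it suffices to prove convexity for $\sigma > |c|^2$.

We use polar coordinates centered at $c$. For $\omega \in S^3$, the ray $c + \R_+ \omega$ leaves $C$ at some distance $\varrho_C(\omega) \in [0,\infty]$. It meets the sphere $|y|^2=\sigma$ at distance
\[\varrho = q - \langle c,\omega \rangle, \qquad \text{where } q = \sqrt{\sigma - |c|^2 + \langle c,\omega \rangle^2}.\]
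Thus $V(\sigma) = \frac{1}{4} \int_{S^3} (\varrho^4-\varrho_C^4)_+ \, d\omega$. For fixed $\omega$, we have $\partial_\sigma \varrho^4 = 2\varrho^3/q$. Since $0 < \varrho \leq 2q$,
\[\frac{\partial}{\partial q} \, \frac{\varrho^3}{q} = \frac{\varrho^2 \, (3q-\varrho)}{q^2} \geq 0.\]
Therefore $\varrho^4$ is convex in $\sigma$, and so is $(\varrho^4-\varrho_C^4)_+$. \\

\begin{proposition}
\label{prop.projection}
Let $\Pi: \R^N \to \R^6$ be a linear map whose restriction to $\Sigma$ is an embedding, and let $J$ be the Jacobian of this restriction. Then
\[\Big ( \int |\Pi \nu| \, d\mu \Big )^2 \geq 4\pi \int_\Sigma f^2 J.\]
\end{proposition}

\textbf{Proof.}
We may treat each component of $\Sigma$ separately, so we assume that $\Sigma$ is connected. Applying \eqref{first.variation} to $X(x) = \Pi^T \Pi x$ shows that $\int |\Pi \nu| \, d\mu > 0$. After multiplying $f$ by a constant, we have $\int |\Pi \nu| \, d\mu = 2 \int_\Sigma f^2 J$, and we must show that $\int_\Sigma f^2 J \geq \pi$. The normalization is the solvability condition for the Neumann problem
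\[\Div_\Sigma(f \, \nabla^\Sigma u) = 2f^2 J - |\Pi(\nabla^\Sigma f + fH)|, \qquad \langle \nabla^\Sigma u,\eta \rangle = |\Pi \eta|.\]
The data are Lipschitz in $\Sigma$ and smooth on $\partial \Sigma$, so there is a solution $u$ of class $C^2$.

Let $z \in \R^6$ with $|z|<1$. By the boundary condition, the function $x \mapsto u(x) - \langle z,\Pi x \rangle$ attains its minimum only at interior points. At such a point, its Hessian $Q$ is positive semidefinite, and $\nabla^\Sigma u$ is the tangential part of $\Pi^T z$. Consequently,
\[f \tr Q = 2f^2 J - |\Pi(\nabla^\Sigma f + fH)| - \langle z,\Pi(\nabla^\Sigma f + fH) \rangle \leq 2f^2 J.\]
This gives $\det Q \leq f^2 J^2$.

We now regard $u$ and $f$ as functions on the surface $\Sigma' = \Pi(\Sigma) \subset \R^6$. Let $I\!I'$ be its second fundamental form, and put $a = |\nabla^{\Sigma'} u|^2$. For an interior point $x \in \Sigma'$, let $C_x$ be the set of all $y \in T_x^\perp \Sigma'$ such that $z = \nabla^{\Sigma'} u(x) + y$ satisfies $|z|<1$ and $u - \langle z,\cdot \rangle$ attains its minimum over $\Sigma'$ at $x$. This set is convex. For $y \in C_x$, define
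\[j_x(y) = \det \big ( D_{\Sigma'}^2 u(x) - \langle I\!I'(x),y \rangle \big ).\]
The form in parentheses is the Hessian $Q$, since the Hessian at a critical point does not depend on the metric. Its determinant is now taken in the metric of $\Sigma'$, so $0 \leq j_x \leq f(x)^2$. Since the form is positive semidefinite and affine in $y$, the function $\sqrt{j_x}$ is concave on $C_x$. Thus the sets $C_{x,\lambda} = \{y \in C_x: j_x(y)>\lambda\}$ are convex.

The map $(x,y) \mapsto \nabla^{\Sigma'} u(x) + y$ has Jacobian $j_x(y)$ at points with $y \in C_x$ (cf. \cite{Brendle1}). Every $z$ with $|z|<1$ has a preimage with $y \in C_x$. This preimage is unique whenever the convex function $z \mapsto \max_{\Sigma'} (\langle z,\cdot \rangle - u)$ is differentiable at $z$, hence for almost every $z$. The area formula therefore gives the identity
\[|B^6| \, s^3 = \int_{\Sigma'} \int_{\{y \in C_x: |y|^2 < s-a(x)\}} j_x(y) \, dy \, d\text{\rm vol}(x)\]
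for $0<s<1$. Equivalently,
\begin{align*}
&|B^4| \int_{\Sigma'} f^2 \, (s-a)_+^2 - |B^6| \, s^3 \\
&= \int_{\Sigma'} \int_0^{f(x)^2} \big | \{y \in T_x^\perp \Sigma' \setminus C_{x,\lambda}: |y|^2 < s-a(x)\} \big | \, d\lambda \, d\text{\rm vol}(x).
\end{align*}
By Lemma \ref{lem.convex}, the right hand side is convex in $s$. Taking two derivatives, we obtain $2 \, |B^4| \int_{\Sigma'} f^2 \geq 6 \, |B^6| \, s$ for almost every $s \in (0,1)$. Since $|B^4| = \frac{\pi^2}{2}$ and $|B^6| = \frac{\pi^3}{6}$, letting $s \to 1$ gives $\int_\Sigma f^2 J = \int_{\Sigma'} f^2 \geq \pi$. \\

We can now prove Theorem \ref{thm.surfaces}. Let $\Pi$ be the orthogonal projection onto a uniformly distributed $6$-dimensional subspace of $\R^N$. The secant and tangent directions of $\Sigma$ form a set of dimension at most $4$, so $\Pi|_\Sigma$ is almost surely an embedding. For every unit vector $\nu$, we have $\E \, |\Pi \nu|^2 = 6/N$.

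To compute $\E \, J$, we may instead fix $\Pi$ and choose the tangent plane at random, as the span of two independent standard Gaussian vectors $G_1,G_2 \in \R^N$. This span is independent of $|G_1 \wedge G_2|$, and $|\Pi G_1 \wedge \Pi G_2| = J \, |G_1 \wedge G_2|$. For Gaussian vectors in $\R^k$, we have $\E \, |G_1 \wedge G_2| = \E \chi_k \, \E \chi_{k-1} = k-1$. Hence $\E \, J = 5/(N-1)$.

Proposition \ref{prop.projection} and the Cauchy-Schwarz inequality now give
\[\frac{6}{N} \, \mu(\Sigma)^2 \geq \E \Big ( \int |\Pi \nu| \, d\mu \Big )^2 \geq \frac{20\pi}{N-1} \int_\Sigma f^2.\]
Since $N=m+2$, this is the assertion of Theorem \ref{thm.surfaces}.

\end{document}
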